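\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\en}{\mathfrak e}
\newcommand{\mo}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\beps}{\bar\varepsilon}
\newcommand{\bE}{\mathbf E}
\newcommand{\bN}{\mathbf N}
\newcommand{\cO}{{\cal O}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cS}{{\cal S}}
\newcommand{\mon}{\psi_{\rm mon}}
\newcommand{\dip}{\psi_{\rm dip}}

\begin{document}

\title{Inspiral of Compact Binaries\\ in the Vlasov-Nordstr\"om System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that a binary star spirals inward by emitting gravitational waves in the Vlasov-Nordstr\"om system, a Lorentz invariant model of self-gravitating collisionless matter. The stars are relativistic equilibria whose internal fields need not be weak. They start near a circular orbit of large radius $L$, and no symmetry is assumed. For times of order $L^3$, that is, for about $L^{3/2}$ revolutions, they keep their shape and obey Newton's equations with gravitational masses different from their inertial masses. Their distance is $(L^3-\Gamma t)^{1/3}+\cO(L^{3/4})$, where $\Gamma$ is given by the dipole formula, until the orbit has shrunk by any prescribed factor.
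\end{abstract}

\section{Introduction and Main Results}

Two stars on a bound orbit emit gravitational waves at the expense of their orbital energy, and so they slowly approach each other. Predicting this inspiral is a central task of post-Newtonian theory. The predictions, such as \cite{peters}, are obtained formally: the stars are replaced by points, the radiated power is computed along a Kepler orbit, and the orbit is adjusted by energy balance. Here we prove such a prediction for a collisionless gas in the scalar theory of gravitation going back to Nordstr\"om, see \cite{cal03}. With the speed of light equal to one, the equations are
\begin{equation}\label{VN}\tag{VN}
\left.\begin{array}{c}\displaystyle
\partial_tf+\frac pH\cdot\nabla_xf-\frac{e^{2\phi}}H\nabla\phi\cdot\nabla_pf=0,
\qquad H=H(\phi,p)=\sqrt{e^{2\phi}+|p|^2},\\[2ex]\displaystyle
\partial_t^2\phi-\Delta\phi=-\mu,\qquad \mu=\int\frac{e^{2\phi}}H f\,dp .
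\end{array}\right\}
\end{equation}
Here $f(t,x,p)\ge0$ is the particle density on phase space $\R^3\times\R^3$ and $\phi(t,x)$ is the potential. We use the canonical momentum. Up to a constant factor, the density in \cite{bauer,cal06} is $e^{4\phi}f(t,x,e^\phi p)$.

Classical solutions of (\ref{VN}) are global \cite{cal06}, and single polytropic steady states are orbitally stable \cite{css}. The Newtonian limit is due to Calogero and Lee \cite{calee}. Bauer \cite{bauer} justified the 1.5 post-Newtonian approximation and found no damping at that order. The radiated power was computed in \cite{bkrr}. Radiation reaction has been derived for plasmas \cite{bauer18} and for rigid charges \cite{ks}, and kinetic models with a prescribed damping term are studied in \cite{kr}. For Einstein's equations we mention the Newtonian and post-Newtonian limits in \cite{rendall,oliynyk} and the motion of one small soliton in \cite{stuart}.

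The approximation theorems for (\ref{VN}) are subject to two restrictions. The field has to be weak everywhere, which excludes compact stars. Moreover, only a bounded number of dynamical times is covered, during which radiation changes the orbit by a vanishing fraction. Our aim is to remove both restrictions for circular binaries.

We begin with the stars. They consist of a degenerate Fermi gas with $k$ components. Fix densities $\kappa_i>0$ and Fermi levels $\bE=(E_1,\dots,E_k)\in(0,1)^k$, and put
\[
\Pi(\phi,E)=\int(E-H)_+\,dp,\qquad W(\phi,\bE)=\sum_i\kappa_i\Pi(\phi,E_i).
\]
A \emph{star} is a radial solution $\phi_a\not\equiv0$ of
\[
\Delta\phi_a=\sigma_a:=-\partial_\phi W(\phi_a,\bE),\qquad\phi_a(\infty)=0 .
\]
For $|v|<1$ let $f_a^i[v]$ be $\kappa_i$ times the indicator function of $\{H(\phi_a(x),p)-v\cdot p<E_i\}$. Then $f_a=\sum_if_a^i[0]$ and $\phi_a$ form a static solution of (\ref{VN}). Its inertial and gravitational masses are
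\[
M_a=\iint Hf_a\,dp\,dx+\frac12\int|\nabla\phi_a|^2dx,\qquad Q_a=\int\sigma_a\,dx .
\]
Two stars $\phi_1,\phi_2$ with the same $\kappa_i$ and $\bE$ form a \emph{stable pair} if there are $c>0$ and a bounded linear map $\lambda:\dot H^1\times\dot H^1\to\R^k$ such that
\begin{equation}\label{stable}
\sum_{a=1,2}\int\Big(|\nabla z_a|^2-D^2W(\phi_a,\bE)[z_a,\lambda(z_1,z_2)]\Big)dx\ge c\sum_{a=1,2}\|\nabla z_a\|^2
\end{equation}
whenever $\int z_a\nabla\sigma_a=0$ for $a=1,2$. Here $D^2W[z,\lambda]$ is the Hessian of $W$, as a quadratic form, evaluated at $(z,\lambda)\in\R^{1+k}$. This is the energy-Casimir criterion for the two stars at infinite distance, with exchange of particles allowed. It is verified in Theorem \ref{thm2} below. We set
\begin{gather*}
M=M_1+M_2,\qquad m=\frac{M_1M_2}M,\qquad g=\frac{Q_1Q_2}{4\pi},\qquad G=\frac gm,\\
\Gamma=\frac g{2\pi}\Big(\frac{Q_1}{M_1}-\frac{Q_2}{M_2}\Big)^2 .
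\end{gather*}

Next we specify the data. For $\xi=(\xi_1,\xi_2)$ write $\phi_\xi=\sum_a\phi_a(\cdot-\xi_a)$. The circular Kepler orbit with separation $L$ starts from
\[
\xi_1^\circ=\frac{M_2}MLe_1,\quad\xi_2^\circ=-\frac{M_1}MLe_1,\quad v_a^\circ=\Omega^\circ e_3\times\xi_a^\circ,\quad\Omega^\circ=\sqrt{G/L^3}.
\]
We consider $f(0)=\sum_if^{\circ i}$ with $f^{\circ i}\in C^1_c$ and $0\le f^{\circ i}\le\kappa_i$, together with $\phi(0)=\phi^0\in C^3_b\cap\dot H^1$ and $\partial_t\phi(0)=\phi^1\in C_b^2$, such that
\begin{equation}\label{IC}\tag{IC}
\left.\begin{array}{c}\displaystyle
\sum_i\iint(1+|p|)\Big|f^{\circ i}-\sum_af_a^i[v_a^\circ](x-\xi_a^\circ,p)\Big|\,dp\,dx\le L^{-3/2},\\[2ex]\displaystyle
\|\phi^0-\phi_{\xi^\circ}\|_\infty+\|\nabla(\phi^0-\phi_{\xi^\circ})\|+\Big\|\phi^1+\sum_av_a^\circ\cdot\nabla\phi_a(\cdot-\xi_a^\circ)\Big\|\le L^{-1}.
\end{array}\right\}
\end{equation}
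Such data are obtained, for instance, by mollifying the $f^i_a[v_a^\circ]$.

\begin{theorem}\label{thm1}
Let $\phi_1,\phi_2$ be a stable pair and let $T_0>0$ satisfy $\Gamma T_0<1$. There are $C,L_0>0$ with the following property. For $L\ge L_0$ and every solution of (\ref{VN}) with data as in (\ref{IC}) there are $C^2$ curves $\eta_1,\eta_2$ such that, with
\[
d=\eta_1-\eta_2,\qquad \alpha_L(t)=(L^3-\Gamma t)^{1/3},
\]
the following statements hold for $0\le t\le T_0L^3$.
\begin{itemize}
\item[(a)] There are points $\xi_a(t)$ with $|\xi_a-\eta_a|\le CL^{1/6}$ and
\[
\Big\|f(t)-\sum_af_a(\cdot-\xi_a,\cdot)\Big\|_{L^1}+\|\nabla(\phi(t)-\phi_\xi)\|\le CL^{-1/2}.
\]
\item[(b)] With $F_1=-F_2=-g\,d/|d|^3$ we have $|M_a\ddot\eta_a-F_a|\le CL^{-5/2}$.
\item[(c)] The orbit stays nearly circular, and its radius is $\alpha_L$:
\[
\big||d|-\alpha_L\big|+|e_3\cdot d|\le CL^{3/4},\qquad\Big|\dot d-\sqrt{G/\alpha_L^3}\;e_3\times d\Big|\le CL^{-3/4}.
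\]
\item[(d)] Continue the $\eta_a$ to $t<0$ with constant velocity, and let $\psi$ be the retarded solution of $\partial_t^2\psi-\Delta\psi=-\sum_a\sigma_a(x-\eta_a(t))$. On $U_t=\{|x-\eta_1(t)|\ge L^{3/2}\}$,
\[
\int_{U_t}|\partial(\phi-\psi)|^2dx\le CL^{-3/2},\qquad
\Big|\frac12\int_{U_t}|\partial\phi|^2dx-\frac g{2\alpha_L}+\frac g{2L}\Big|\le CL^{-5/4}.
\]
\end{itemize}
\end{theorem}

If $\Gamma>0$, then $T_0$ may be chosen so that the orbit shrinks by any given factor. Part (d) identifies the emitted wave, and shows that it carries the energy lost by the orbit. The second theorem provides stars to which this applies.

\begin{theorem}\label{thm2}
There are stable pairs with $k=2$ and $\Gamma>0$. The central potential $\phi_2(0)$ can be made smaller than any prescribed number.
\end{theorem}

Let us compare these results with \cite{bauer}. In the units of the orbit, the speed of light is of order $c=L^{1/2}$ and the inspiral takes a time of order $c^3$. The damping is therefore of 1.5 post-Newtonian order. In weak fields this order is free of damping because gravitational and inertial mass agree. For a relativistic star they do not: $Q_a=M_a-\|\nabla\phi_a\|^2$ by (\ref{virial}) below. This is the effect predicted by Nordtvedt \cite{nordtvedt}, and the resulting dipole radiation was predicted by Eardley \cite{eardley}, both for scalar-tensor theories; see \cite{def,mw} for the formal theory. We know of no earlier proof of an inspiral of self-gravitating bodies, over the radiation reaction time, in a relativistic theory of gravitation. Eccentric orbits and the merger are not treated. If $\Gamma=0$, Theorem \ref{thm1} shows that the orbit persists for any multiple of $L^3$, but it does not reach the quadrupole time scale $L^4$.

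On so long a time interval we control the solution only in the energy norm, so particles may leave the stars or pass from one to the other. The proof follows the amount by which the energy of the binary exceeds that of a circular orbit with the same angular momentum. This excess controls the distance to a circular binary, and it changes essentially only through a flux at distance $\sim L^{3/2}$. The flux of escaping matter and of stray waves is absorbed by a Morawetz estimate. The flux of the dipole wave is, to the required order, a time derivative.

Several tools are classical. The lower bound for the energy uses the energy-Casimir method \cite{gr}, a reduction to the potential in the spirit of \cite{lmr}, and modulation \cite{weinstein}. Newtonian binaries were constructed as energy minimizers at fixed angular momentum in \cite{mccann}. Reading off the motion from the stress around each body goes back to \cite{eih}, and radial multipliers to \cite{morawetz}; see \cite{perthame} for kinetic equations.

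Section \ref{prop} recalls the facts about (\ref{VN}) and its stars that we need. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{proof1} and \ref{proof2}. The appendix, Section \ref{app}, contains two lemmas on the linear wave equation.
\smallskip

\noindent{\bf Notation:} $\|\cdot\|$ is the norm of $L^2(\R^3)$, $\dot H^1=\{z\in L^6:\nabla z\in L^2\}$, and $\partial=(\partial_t,\nabla)$. We write $A\lesssim B$ or $A=\cO(B)$ if $|A|\le CB$ with $C$ independent of $L$, $t$ and the data. Constants may depend on the stars, on $T_0$ and on a small parameter $\delta$ introduced below. Constants with an index, such as $c_0$ or $C_1$, do not depend on $\delta$. We always take $L$ large after all other parameters have been fixed.

\section{Some properties of (\ref{VN}) and of its stars}\label{prop}

We quote \cite[Thm.~1]{cal06}.

\begin{proposition}
Data $0\le f(0)\in C^1_c$, $\phi^0\in C^3_b\cap H^1$, $\phi^1\in C^2_b\cap L^2$ launch a unique global solution $(f,\phi)\in C^1\times C^2$ of (\ref{VN}).
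\end{proposition}

By finite speed of propagation, $H^1$ may be replaced by $\dot H^1$. The characteristic flow preserves volume. Transporting each $f^{\circ i}$ gives $f=\sum_if^i$ with $0\le f^i\le\kappa_i$, and $\bN=(\iint f^i)_{i}$ is constant. The densities
\begin{gather*}
\en=\int Hf\,dp+\tfrac12|\partial\phi|^2,\qquad\mo=\int pf\,dp-\phi_t\nabla\phi,\\
\mathbb S=\int\frac{p\otimes p}Hf\,dp+\nabla\phi\otimes\nabla\phi+\tfrac12(\phi_t^2-|\nabla\phi|^2)\,{\rm Id}
\end{gather*}
satisfy
\begin{equation}\label{cons}
\partial_t\en+{\rm div}\,\mo=0,\qquad\partial_t\mo+{\rm div}\,\mathbb S=0 .
\end{equation}
For the matter parts alone the right-hand sides are $\mu\phi_t$ and $-\mu\nabla\phi$. Put $\varpi=\int|p|^2H^{-1}f\,dp$. Then $|\mo|\le\en$ and
\begin{equation}\label{elem}
\mu\le\int Hf\,dp,\qquad\Big|\int pf\,dp\Big|^2\le\varpi\int Hf\,dp,\qquad\mu\lesssim\varpi^{3/5}\ \text{ where }\phi\le0 .
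\end{equation}
For the last bound split the integral at $|p|=s$. This gives $\mu\lesssim s^3+s^{-2}\varpi$, and we optimize in $s$.

The function $\Pi$ is the pressure of a Fermi gas:
\[
\Pi=\frac13\int_{H<E}\frac{|p|^2}H\,dp,\qquad\Pi_E=\frac{4\pi}3(E^2-e^{2\phi})_+^{3/2},\qquad-\Pi_\phi=\int_{H<E}\frac{e^{2\phi}}H\,dp .
\]
It vanishes for $\phi\ge\log E$. For $\phi\in\R$ and $E$ in a compact subset of $(0,\infty)$, its derivatives of order at most two are bounded and uniformly H\"older continuous with exponent $1/2$. For $|v|<1$ and $\gamma=(1-|v|^2)^{-1/2}$,
\begin{equation}\label{boost}
\int(E-H+v\cdot p)_+\,dp=\Pi(\phi,\gamma E).
\end{equation}
Indeed, a Lorentz transformation gives $H-v\cdot p=H'/\gamma$ and $dp=\gamma(1+v\cdot p'/H')\,dp'$, and the odd term integrates to zero. Differentiating (\ref{boost}) in $E$, $v$ and $\phi$ yields
\begin{equation}\label{moments}
\int_{H-v\cdot p<E}\Big(1,\ p,\ \frac{e^{2\phi}}H\Big)dp=\big(\gamma\Pi_E,\ \gamma^3E\,\Pi_E\,v,\ -\Pi_\phi\big)(\phi,\gamma E).
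\end{equation}

For a star, $\sigma_a\ge0$ is of class $C^{1,1/2}$ and has compact support, outside of which $\phi_a=-Q_a/(4\pi|x|)$. Let $\bN_a=\int\partial_\bE W(\phi_a,\bE)\,dx$ be its particle numbers. We have $\int Hf_a\,dp=\bE\cdot\partial_\bE W-W=\sigma_a+3W$, and Pohozaev's identity reads $\|\nabla\phi_a\|^2=6\int W$. Hence
\begin{equation}\label{virial}
M_a=\bE\cdot\bN_a+\tfrac13\|\nabla\phi_a\|^2,\qquad Q_a=M_a-\|\nabla\phi_a\|^2 .
\end{equation}

\section{Proof of Theorem \ref{thm1}}\label{proof1}

\subsection{The trajectories and the bootstrap assumptions}

Put
\[
\ell=(1-\Gamma T_0)^{1/3},\qquad\tau=L^{4/3},\qquad R=\delta L^{3/2},
\]
where $\delta\in(0,1/4)$ is small and will be fixed in Section \ref{concl}. Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For given $\eta_a$ let
\[
\chi_a=\chi\Big(\frac{10|x-\eta_a|}{\ell L}\Big),\qquad P_a=\int\chi_a\mo\,dx,\qquad D_a=\int\chi_a(x-\eta_a)\en\,dx .
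\]
We define the trajectories by the ordinary differential equations
\begin{equation}\label{eta}
M_a\ddot\eta_a=F_a+\frac2\tau(P_a-M_a\dot\eta_a)+\frac{D_a}{\tau^2},\qquad\eta_a(0)=\xi_a^\circ,\quad M_a\dot\eta_a(0)=P_a(0).
\end{equation}
The last two terms make $\eta_a$ follow the star. Let $Y=(M_1\eta_1+M_2\eta_2)/M$.

We also need a center $Z(t)$ for the whole binary. Write
\[
r=|x-Z|,\quad\omega=\frac{x-Z}r,\quad\partial_\theta=(e_3\times(x-Z))\cdot\nabla,\quad\zeta=\chi(r/R),\quad\zeta'=\partial_r\zeta,
\]
and $\cS=\{R\le r\le2R\}$. We require that $Z(0)=0$ and that $\int\zeta(x-Z)\en\,dx$ be constant. By (\ref{cons}) this is the differential equation
\begin{equation}\label{Z}
\dot Z\int\zeta\en=P+\int(x-Z)\,\nabla\zeta\cdot(\mo-\en\dot Z),\qquad P=\int\zeta\mo .
\end{equation}

With $\psi\le0$ as in Theorem \ref{thm1}(d), put
\[
w=\phi-\psi,\qquad u=\phi-(1-\zeta)\psi=w+\zeta\psi .
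\]
The energy without the emitted wave, and the angular momentum of the binary, are
\[
{\cal E}=\iint Hf+\frac12\int\big(\zeta|\partial\phi|^2+(1-\zeta)|\partial w|^2\big),\qquad J=e_3\cdot\int\zeta\,(x-Z)\times\mo .
\]
The circular Kepler orbit with angular momentum $J$ has radius $\alpha=J^2/(mg)$, frequency $\Omega=J/(m\alpha^2)=\sqrt{G/\alpha^3}$ and energy $-g/(2\alpha)$. Our basic functional is
\begin{equation}\label{L}
\cL={\cal E}-M_*+\frac g{2\alpha},\qquad\dot\cL=\dot{\cal E}-\Omega\dot J,
\end{equation}
with the constant $M_*=M+\bE\cdot(\bN-\bN_1-\bN_2)$.

Let $C_0=2\max(\sqrt{G/\ell},G/\ell^2)$. We work on the maximal subinterval $[0,t_*)$ of $[0,T_0L^3]$ on which $\eta_a$ and $Z$ exist and
\begin{gather}
\begin{gathered}
\ell L/2\le|e_3\times d|\le|d|\le2L,\qquad|\eta_a-Z|\le3L,\\
|\dot\eta_a|\le C_0L^{-1/2},\qquad|\ddot\eta_a|\le C_0L^{-2},\qquad|\dot Z|\le L^{-1/2},
\end{gathered}\label{A1}\tag{A1}\\[1ex]
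\begin{gathered}
J>0,\qquad\ell L/2\le\alpha\le2L,\qquad\cL\le L^{-5/4},\\
\|\nabla(u-\phi_\xi)\|\le L^{-1/2}\ \text{ for some $\xi$ with }|\xi_a-\eta_a|\le L^{1/2}.
\end{gathered}\label{A2}\tag{A2}
\end{gather}
From (\ref{IC}), (\ref{moments}) and (\ref{virial}) we find at $t=0$
\begin{equation}\label{init}
|\bN-\bN_1-\bN_2|+|P_a-M_av_a^\circ|+\Big|\int\mo\Big|+|\dot Z|\lesssim L^{-1},\qquad|D_a|\lesssim\log L .
\end{equation}
So (\ref{A1}) holds near $t=0$. For (\ref{A2}) see Lemma \ref{start}. Assumption (\ref{A1}) implies the bounds on $\psi$ in Lemma \ref{ret}(a), which we use freely. In particular $|\psi|+R|\partial\psi|\lesssim R^{-1}$ for $r\ge R$.

\subsection{The energy at fixed angular momentum}

Fix a time at which (\ref{A1}) holds. Consider $\xi\in\R^6$, $\Omega'\in\R$ and $\lambda\in\R^k$ such that, with $z=u-\phi_\xi$,
\begin{equation}\label{param}
|\xi_a-\eta_a|\le2L^{1/2},\qquad|\Omega'|\le C_1L^{-3/2},\qquad\|\nabla z\|+|\lambda|\lesssim L^{-1/2}.
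\end{equation}
Here $C_1$ is large enough to cover the two choices of $\Omega'$ made below. Put
\[
X=\Omega'\zeta\,e_3\times(x-Z),\qquad v_a=X(\xi_a),\qquad K_i=H-X\cdot p-E_i-\lambda_i,
\]
so that $|X|\le2C_1\delta$. With $f_*^i=\kappa_i{\bf 1}_{\{K_i<0\}}$ define
\[
{\cal X}=\sum_i\iint|K_i|\,|f^i-f^i_*|,\qquad\eps_0=\|\nabla z\|^2+\|u_t+X\cdot\nabla u\|^2+{\cal X}+L^{-3/2}.
\]
The inequality $\eps_0\ge L^{-3/2}$ will often be used to absorb error terms.

Choose $c_*>0$ with $E_i\le e^{-4c_*}$ for all $i$, and $\rho_0$ with $|\phi_a|\le c_*/2$ for $|x|\ge\rho_0$. Let $\rho=\min_a|x-\xi_a|$ and $B_a=\{|x-\xi_a|\le\rho_0\}$. By Sobolev's inequality the set ${\cal Z}=\{z<-c_*\}$ has measure $\cO(L^{-3})$. For small $\delta$,
\begin{equation}\label{gap}
K_i\ge c(1+H)\qquad\text{for }x\notin B_1\cup B_2\cup{\cal Z},
\end{equation}
with $c>0$ independent of $\delta$.

\begin{lemma}\label{expand}
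We have
\begin{align*}
{\cal E}-\Omega'J={}&M_*-\frac g{|\xi_1-\xi_2|}-\frac12\sum_aM_a|v_a|^2\\
&+{\cal X}+\frac12\|u_t+X\cdot\nabla u\|^2+\frac12{\cal Q}+\cO\big(L^{-3/4}\sqrt{\eps_0}+L^{-1/4}\eps_0\big),
\end{align*}
where ${\cal Q}=\|\nabla z\|^2-\|X\cdot\nabla z\|^2-\sum_a\int D^2W(\phi_a(x-\xi_a),\bE)[z,\lambda]\,dx$.
\end{lemma}

\begin{proof}
We write $\simeq$ for equality up to the stated error. On $\cS$, both $\partial\phi$ and $\partial w$ equal $\partial u+\cO(R^{-2})$, and $\|\partial u\|_{L^2(\cS)}\lesssim\sqrt{\eps_0}$. So we may replace $\phi$ and $w$ by $u$ in the field terms of ${\cal E}-\Omega'J$. Since $0\le f^i\le\kappa_i$, we have $K_i(f^i-f^i_*)=|K_i||f^i-f_*^i|$. With $\gamma=(1-|X|^2)^{-1/2}$, (\ref{boost}) gives
\begin{align*}
{\cal E}-\Omega'J\simeq{}&(\bE+\lambda)\cdot\bN-\int W(\phi,\gamma(\bE+\lambda))+{\cal X}\\
&+\tfrac12\|u_t+X\cdot\nabla u\|^2+\tfrac12\|\nabla u\|^2-\tfrac12\|X\cdot\nabla u\|^2 .
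\end{align*}
We expand three of these terms. Below, $\phi_a$ and $\sigma_a$ are centered at $\xi_a$.

Outside $B_1\cup B_2$ the integral of $W$ is $\cO(|{\cal Z}|)$. On $B_a$ we have $\phi=\phi_a+\phi_{3-a}+z$ with $\phi_{3-a}=\cO(L^{-1})$, and $\gamma=1+\frac12|v_a|^2+\cO(L^{-2})$. Newton's theorem gives $\int\sigma_a\phi_{3-a}=-g/|\xi_1-\xi_2|$. Taylor's formula, with a remainder of order $5/2$, yields
\begin{align*}
\int W(\phi,\gamma(\bE+\lambda))\simeq\sum_a\Big\{&\int W(\phi_a,\bE)-\int\sigma_az+\frac g{|\xi_1-\xi_2|}\\
&+\bN_a\cdot\big(\lambda+\tfrac12|v_a|^2\bE\big)+\frac12\int D^2W(\phi_a,\bE)[z,\lambda]\Big\}.
\end{align*}
Next,
\[
\tfrac12\|\nabla u\|^2=\sum_a\Big\{\tfrac12\|\nabla\phi_a\|^2-\int\sigma_az\Big\}+\frac g{|\xi_1-\xi_2|}+\tfrac12\|\nabla z\|^2 .
\]
Finally, $|v_a|\lesssim L^{-1/2}$, $|X-v_a|\lesssim L^{-3/2}\min(|x-\xi_a|,R)$ and $|\nabla\phi_a|\lesssim(1+|x-\xi_a|)^{-2}$. Therefore
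\begin{equation}\label{Xv}
\|(X-v_a)\cdot\nabla\phi_a\|+\big\||X|^2\nabla\phi_a\big\|\lesssim L^{-3/4}.
\end{equation}
Likewise the integrals of $(v_1\cdot\nabla\phi_1)(v_2\cdot\nabla\phi_2)$ and of $(v_a\cdot\nabla\phi_a)((X-v_b)\cdot\nabla\phi_b)$ are $\cO(L^{-2}\log L)$. Hence
\[
\|X\cdot\nabla u\|^2\simeq\tfrac13\sum_a|v_a|^2\|\nabla\phi_a\|^2+\|X\cdot\nabla z\|^2 .
\]
Now add up, using (\ref{virial}) and $\lambda\cdot(\bN-\bN_1-\bN_2)\simeq0$.
\end{proof}

The next lemma says what a small $\eps_0$ means for the solution.

\begin{lemma}\label{struct}
Suppose that $\eps_0\lesssim L^{-1}$. Then
\begin{gather}
\int_{\rho>\rho_0}\int(1+H)f\le C_2\eps_0,\qquad\int_{B_a}|\mu-\sigma_a(x-\xi_a)|\lesssim\sqrt{\eps_0},\label{s1}\\
\int_{r\le2R}\Big(|\nabla(\phi-\phi_\xi)|^2+\Big|\phi_t+\sum_av_a\cdot\nabla\phi_a(x-\xi_a)\Big|^2\Big)+\int_\cS\en\lesssim\eps_0,\label{s2}\\
\int_{r\ge5L}\min(1,r/R)^2\Big(|\partial w|^2+\frac{w^2}{r^2}\Big)\le C_2\eps_0+CL^{-3/2},\label{s3}\\
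\int_{5L\le r\le40L}\Big(|\partial w|^2+\frac{w^2}{r^2}\Big)+\int(1-\chi_1-\chi_2)\,\en\lesssim L^{-1},\label{s4}
\end{gather}
and the norms in Theorem \ref{thm1}(a) are $\cO(L^{-1/2})$. Furthermore
\begin{gather}
\Big|\int\chi_a\en-M_a\Big|+|P_a-M_av_a|\lesssim\sqrt{\eps_0},\qquad D_a=(\xi_a-\eta_a)\int\chi_a\en+\cO(\log L),\label{s5}\\
\int\zeta(x-Z)\en=M(Y-Z)+\cO(L^{1/2}),\label{s6}\\
J=\sum_ae_3\cdot((\eta_a-Z)\times P_a)+\cO(R\eps_0).\label{s7}
\end{gather}
\end{lemma}

\begin{proof}
We have $1+H\lesssim1+|K_i|$. Hence $\int(1+H)f^i\,dp\lesssim1+\int|K_i||f^i-f^i_*|\,dp$ at every $x$. We use this on ${\cal Z}$ and (\ref{gap}) elsewhere to obtain the first bound in (\ref{s1}).

For small $s$ the set $\{|K_i|\le s\}$ has measure $\cO(s)$ in phase space, by (\ref{moments}) and (\ref{gap}). Choosing $s=\sqrt{\eps_0}$ we get
\[
\iint(1+H)|f^i-f^i_*|\lesssim s+{\cal X}/s\lesssim\sqrt{\eps_0}.
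\]
By (\ref{boost}) and (\ref{moments}), the moments of $\sum_if_*^i$ against $e^{2\phi}/H$, $H$ and $p$ agree on $B_a$ with
\[
\sigma_a,\qquad\int H(\phi_a,p)f_a\,dp,\qquad\big(\bE\cdot\partial_\bE W(\phi_a,\bE)\big)v_a,
\]
centered at $\xi_a$, up to $\cO(|z|+L^{-1}+|\lambda|)$. Similarly $\int|f_*^i-f_a^i[0]|\,dp\lesssim|z|+L^{-1/2}$ there. In both of our applications $|\lambda|\lesssim\|\nabla z\|$, and we include this among the hypotheses (\ref{param}) from now on. Then (\ref{s1}) and the $L^1$ bound on $f$ follow.

The bounds (\ref{s2})--(\ref{s4}), and the bound on $\nabla(\phi-\phi_\xi)$, follow from $u=\phi_\xi+z$, (\ref{Xv}), Hardy's inequality and Lemma \ref{ret}(a). Here we use that $\|\partial((1-\zeta)\psi)\|^2\lesssim R^{-1}+L^{-4}t\lesssim L^{-1}$. The moments above, (\ref{s2}) and (\ref{virial}) give the first part of (\ref{s5}), and also $\int_{r\le2R}|\mo|\lesssim L^{-1/2}$. By the Cauchy-Schwarz inequality,
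\[
\int\chi_a\rho\,\en\lesssim\log L,\qquad\int_{r\le2R}\rho\,\en\lesssim\log L+R\eps_0,\qquad\int_{r\le2R}\rho\,|\mo|\lesssim1+\sqrt{R\eps_0}+R\eps_0 .
\]
Since $\zeta(x-Z)-\sum_a\chi_a(\xi_a-Z)=\cO(\rho)$ and $|\xi_a-\eta_a|\le2L^{1/2}$, the remaining claims follow.
\end{proof}

\begin{lemma}\label{start}
At $t=0$ we have $|\cL|\lesssim L^{-3/2}$, $|\alpha-L|\lesssim L^{3/4}$ and $\|\nabla(u-\phi_{\xi^\circ})\|\lesssim L^{-3/4}$. In particular $t_*>0$. The constant $\int\zeta(x-Z)\en$ is $\cO(L^{1/2})$.
\end{lemma}

\begin{proof}
Take $\xi=\xi^\circ$, $\Omega'=\Omega^\circ$ and $\lambda=0$. On $B_a$ and for bounded $p$, the function $K_i$ differs by $\cO(L^{-1})$ from the one defining $f_a^i[v_a^\circ]$. So (\ref{IC}) gives ${\cal X}\lesssim L^{-3/2}$, and with (\ref{Xv}) also $\eps_0\lesssim L^{-3/2}$. Now (\ref{s6}) gives the last claim. By (\ref{s5}) and (\ref{s7}), $J=J^\circ+\cO(L^{1/4})$ with $J^\circ=m\Omega^\circ L^2$. By Lemma \ref{expand},
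\[
\cL=-\frac{3g}{2L}+\Omega^\circ J+\frac{mg^2}{2J^2}+\cO(L^{-3/2}).
\]
The explicit function of $J$ has a double zero at $J^\circ$, and its second derivative is $\cO(L^{-2})$.
\end{proof}

\begin{lemma}\label{coerc}
For each $t<t_*$ there are parameters as in (\ref{param}), with $|\lambda|\lesssim\|\nabla z\|$, such that
\[
\eps:=\eps_0+L^{-3}\big((|\xi_1-\xi_2|-\alpha)^2+(e_3\cdot(\xi_1-\xi_2))^2\big)
\]
satisfies
\begin{equation}\label{coer}
c_0\eps-CL^{-3/2}\le\cL\le C\eps .
\end{equation}
Moreover $|Y-Z|\lesssim L^{1/2}$ and $\Omega'=\Omega(1+\cO(\sqrt{L\eps}))$.
\end{lemma}

\begin{proof}
Minimize $\|\nabla(u-\phi_\xi)\|$ over the unit balls around the points provided by (\ref{A2}). On the boundary this norm is bounded below by a positive constant. So the minimum is interior, and $\int z\nabla\sigma_a(x-\xi_a)=0$. Put
\[
z_a(x)=\chi\Big(\frac{4\log(2+|x|)}{\log L}\Big)z(x+\xi_a),\qquad\lambda=\lambda(z_1,z_2).
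\]
Hardy's inequality gives $\sum_a\|\nabla z_a\|^2\le(1+C/\log L)\|\nabla z\|^2$. We may assume $c<1$ in (\ref{stable}). Then, for small $\delta$,
\[
{\cal Q}\ge(1-4C_1^2\delta^2)\|\nabla z\|^2-(1-c)\sum_a\|\nabla z_a\|^2\ge\frac c2\|\nabla z\|^2 .
\]
Let $I=\sum_aM_a|e_3\times(\xi_a-Z)|^2\ge m|e_3\times(\xi_1-\xi_2)|^2$, and choose $\Omega'=J/I$. By Lemma \ref{expand} and Young's inequality,
\begin{equation}\label{amend}
\cL-\Big(\frac{J^2}{2I}-\frac g{|\xi_1-\xi_2|}+\frac g{2\alpha}\Big)
\end{equation}
lies between $c'\eps_0-CL^{-3/2}$ and $C\eps_0$, with $c'>0$ independent of $\delta$. The bracket is $\cO(L^{-1})$. Hence $\eps_0\lesssim L^{-1}$, and Lemma \ref{struct} applies. By (\ref{s6}) and Lemma \ref{start}, $|Y-Z|\lesssim L^{1/2}$.

Writing $\xi'=\xi_1-\xi_2$, we conclude that $I=m|e_3\times\xi'|^2+\cO(L)$. Up to $\cO(L^{-2})$ the bracket in (\ref{amend}) is therefore
\[
\frac g{2\alpha}\Big(\frac\alpha{|\xi'|}-1\Big)^2+\frac{g\alpha}2\Big(\frac1{|e_3\times\xi'|^2}-\frac1{|\xi'|^2}\Big),
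\]
which is comparable to $\eps-\eps_0$. This proves (\ref{coer}). It also shows that $I=m\alpha^2(1+\cO(\sqrt{L\eps}))$.
\end{proof}

We keep this choice of parameters and put $\beps(t)=\sup_{s\le t}\eps(s)$. By (\ref{A2}),
\begin{equation}\label{range}
L^{-3/2}\le\eps\le\beps\lesssim L^{-5/4}.
\end{equation}

\subsection{The equations of motion}

It is essential that the errors in (\ref{o1}) and (\ref{o3}) below are linear in $\beps$.

\begin{lemma}\label{orbit}
On $[0,t_*)$ we have
\begin{gather}
M_a\ddot\eta_a=F_a+\cO(\beps/L),\qquad|\xi_a-\eta_a|\lesssim L^{5/3}\beps,\label{o1}\\
|P|+|\dot Z|\lesssim L^{-1},\qquad|\dot Y|+R|\ddot Y|\lesssim L^{1/2}\beps,\label{o2}\\
m\,e_3\cdot(d\times\dot d)=J(1+\cO(L\beps)),\label{o3}\\
\big||d|-\alpha\big|+|e_3\cdot d|\lesssim L^{3/2}\sqrt{\beps},\qquad|\dot d-\Omega e_3\times d|\lesssim\sqrt{\beps}.\label{o4}
\end{gather}
\end{lemma}

\begin{proof}
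By (\ref{cons}),
\begin{align*}
\dot P_a&=\int\big(\mathbb S\nabla\chi_a-(\dot\eta_a\cdot\nabla\chi_a)\mo\big),\\
\dot D_a&=P_a-\dot\eta_a\int\chi_a\en+\int(x-\eta_a)\nabla\chi_a\cdot(\mo-\en\dot\eta_a).
\end{align*}
Let ${\cal A}={\rm supp}\,\nabla\chi_a$. There $\rho$ is comparable to $L$, and (\ref{s1}), (\ref{s2}) give
\[
\int_{\cal A}\Big(\int Hf\,dp+\phi_t^2+|\nabla(\phi-\phi_\eta)|^2\Big)\lesssim\eps,\qquad\int_{\cal A}\en\lesssim\frac1L,\qquad\int_{\cal A}|\mo|\lesssim\sqrt{\eps/L}.
\]
Up to $\cO(\eps/L)$, two terms thus remain in $\dot P_a$. The first is the static stress of $\phi_\eta$, which contributes $-\int\chi_a\Delta\phi_\eta\nabla\phi_\eta=F_a$. The second is linear in $\nabla(\phi-\phi_\eta)$. After an integration by parts it has the form $\int\Phi\,(\phi-\phi_\eta)$, where $\Phi$ is supported in ${\cal A}$ and $|\Phi|+L|\nabla\Phi|\lesssim L^{-4}$. On ${\cal A}$ we have $\phi-\phi_\eta=w+\cO(L^{-3/2})$ by Lemma \ref{ret}(a). Lemma \ref{avg} with $\varrho=L$ shows that this term is $\cO(L^{-5/2})$. Hence $\dot P_a=F_a+\cO(\beps/L)$.

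For $y_a=P_a-M_a\dot\eta_a$ we obtain from (\ref{eta}) and (\ref{s5})
\[
\dot D_a=y_a+\cO(L^{1/4}\beps),\qquad\dot y_a=-\frac2\tau y_a-\frac{D_a}{\tau^2}+\cO(\beps/L).
\]
The homogeneous system has the double eigenvalue $-1/\tau$. Since $y_a(0)=0$ and $|D_a(0)|\lesssim\log L$, it follows that
\[
|y_a|+|D_a|/\tau\lesssim L^{1/3}\beps .
\]
Together with (\ref{eta}) and (\ref{s5}) this proves (\ref{o1}).

The total momentum is conserved. So $|P|+|P_1+P_2|\lesssim L^{-1}$ by (\ref{init}) and (\ref{s4}). The matrix multiplying $\dot Z$ in (\ref{Z}) is $M\,{\rm Id}+o(1)$, and (\ref{o2}) follows. Inserting $P_a=M_a\dot\eta_a+y_a$ in (\ref{s7}) gives (\ref{o3}), because $|Y-Z||\dot Y|\lesssim1$. Finally, (\ref{o4}) follows from Lemma \ref{coerc} and $\dot\eta_a=v_a+\cO(\sqrt{\beps})$.
\end{proof}

\subsection{A Morawetz estimate outside the binary}

Fix a smooth function $h_0$ on $(0,\infty)$ with $h_0'>0$, $h_0(s)=s^5/2$ for $s\le1$, and $h_0(s)=1-s^{-1/4}$ for large $s$. Put
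\[
b(r)=\frac1Rh_0'\Big(\frac rR\Big),\qquad h(r)=\Big(1-\chi\Big(\frac r{10L}\Big)\Big)h_0\Big(\frac rR\Big),\qquad h_1=\frac hr+\Big(\frac12-c\Big)h',
\]
where $c\in(0,1/2)$ is so small that $2c\,h_0'(s)\le h_0(s)/s$. Define
\[
{\cal M}=\int\Big\{h\,\omega\cdot\Big(\int pf\,dp-w_t\nabla w\Big)-h_1ww_t\Big\},\qquad\cB=\int_{r\ge5L}b\Big(|\partial w|^2+\frac{w^2}{r^2}+\varpi\Big).
\]

\begin{lemma}\label{mor}
There is a function $a(t)\ge0$ with $\int_0^{t_*}a\,dt\lesssim L^{-2}$ such that
\[
|{\cal M}|\le C_3\eps+CL^{-3/2},\qquad\dot{\cal M}\ge c_1\cB-CL^{-3}\beps-a .
\]
\end{lemma}

\begin{proof}
The first bound follows from (\ref{s1}) and (\ref{s3}). On $r\ge5L$ the finite energy function $w$ solves $w_{tt}-\Delta w=-\mu$. Split $\varpi=\varpi_r+\varpi_\perp$ and $\nabla w=\omega\,\partial_rw+\nabla_\perp w$ into radial and tangential parts. Integration by parts gives
\begin{align*}
\dot{\cal M}={}&\int\Big\{h'\big(\varpi_r+(\partial_rw)^2\big)+\frac hr\big(\varpi_\perp+|\nabla_\perp w|^2\big)+c\,h'(w_t^2-|\nabla w|^2)\Big\}\\
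&-\frac12\int w^2\Delta h_1+\int h_1w\mu-\int h\mu\,\partial_r\psi+{\cal M}_Z,
\end{align*}
where ${\cal M}_Z$ collects the terms containing $\dot Z$.

For $5L\le r\le40L$ the weights $b$, $h'$, $h/r$ and $r^2\Delta h_1$ are $\cO(L^{-7/2})$. By (\ref{s4}) this region contributes $\cO(L^{-9/2})=\cO(L^{-3}\beps)$ to $\cB$ and to the first two integrals. For $r\ge20L$ the first integrand is at least a fixed multiple of $b(|\partial w|^2+\varpi)$, independent of $\delta$. There also $|\Delta h_1|\lesssim b/r^2$, since $\Delta(h/r)=h''/r$. It therefore suffices to bound each of
\[
\int_{r\ge10L}\frac{bw^2}{r^2},\qquad\int h_1w_-\mu,\qquad\int h\mu|\nabla\psi|,\qquad|{\cal M}_Z|
\]
by $\vartheta\cB+C_\vartheta(L^{-3}\beps+a)$ for every small $\vartheta>0$. Let $\varrho$ run through the numbers $10L\cdot2^j$, $j\ge0$, and let $A_\varrho=\{\varrho\le r\le2\varrho\}$.

For the first term, compare $w$ on $A_\varrho$ with its mollification at the scale $\vartheta\varrho$. Poincar\'e's inequality and Lemma \ref{avg} give
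\[
\int_{A_\varrho}\frac{bw^2}{r^2}\le C\vartheta^2\int_{\varrho/2\le r\le4\varrho}b|\nabla w|^2+C_\vartheta\,b(\varrho)\Big(\frac{\beps}\varrho+\frac L{\varrho^3}+a_\varrho^2\Big).
\]
We have $\sum b(\varrho)/\varrho\lesssim R^{-2}$, $\sum b(\varrho)/\varrho^3\lesssim R^{-4}$ and $\sum b(\varrho)\varrho\lesssim1$. So we may take for $a$ a multiple of $\sum b(\varrho)a_\varrho^2$.

The second term accounts for the self-attraction of the escaped matter. Where $w<0$ we have $\phi=\psi+w<0$. By (\ref{elem}), (\ref{s1}) and interpolation between $L^1$ and $L^{5/3}$,
\[
\|\mu{\bf 1}_{\{w<0\}}\|_{L^{6/5}(A_\varrho)}\lesssim\eps^{7/12}\Big(\int_{A_\varrho}\varpi\Big)^{1/4}.
\]
Sobolev's inequality on $A_\varrho$ and Young's inequality now give
\[
\int h_1w_-\mu\le\vartheta\cB+C_\vartheta\,\eps^{7/3}\sum_\varrho\frac{h_0(\varrho/R)^4}{\varrho^4b(\varrho)^3}\le\vartheta\cB+C_\vartheta\frac{\eps^{7/3}}R .
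\]
By (\ref{range}), $\eps^{4/3}/R\lesssim L^{-3}$.

The third term is $\cO(\eps/R^2)$ because $h|\nabla\psi|\lesssim R^{-2}$. For the last term, note that $|\partial_t(h\omega)|+r|\partial_th_1|\lesssim|\dot Z|h_0(r/R)/r$ and $h_0(r/R)^2/(r^2b)\lesssim R^{-1}\min(1,r/R)^2$. By (\ref{elem}), (\ref{s1}) and (\ref{s3}),
\[
|{\cal M}_Z|\le\vartheta\cB+C_\vartheta|\dot Z|^2\eps/R,
\]
and (\ref{o2}) completes the proof.
\end{proof}

\subsection{The flux of energy and angular momentum}

From (\ref{cons}) and the wave equation for $w$ we obtain
\begin{align}
\dot{\cal E}&=-\int\zeta'(\phi_t\partial_r\phi-w_t\partial_rw)-\frac12\int\dot Z\cdot\nabla\zeta\,(|\partial\phi|^2-|\partial w|^2)+\int(1-\zeta)\mu\psi_t,\label{Edot}\\
\dot J&=\int\zeta'\partial_\theta\phi\,\partial_r\phi+\cO\Big(\int_\cS\varpi+|\dot Z|\int_\cS|\mo|+|\dot Z\times P|\Big).\label{Jdot}
\end{align}
The constant in (\ref{Jdot}) is absolute. Lemmas \ref{struct} and \ref{orbit} give the rough bounds
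\begin{equation}\label{rough}
|\dot J|\lesssim\eps,\qquad|\dot\cL|\lesssim\eps/R .
\end{equation}
We use them for $t\le3R$. For later times we need to gain a factor $1/R$. Let $q=m(Q_1/M_1-Q_2/M_2)$ and
\[
{\cal N}=L^{-3}\beps+L^{-3/2}\sqrt{\beps\,\cB}.
\]

\begin{lemma}\label{flux}
For $3R\le t<t_*$ there is a function ${\cal R}$ with $|{\cal R}|\lesssim L^{-3/4}\sqrt\eps$ such that
\begin{align}
\dot\cL&\le\dot{\cal R}+C_4\delta\,\cB+C{\cal N},\label{f1}\\
\dot J&=-\frac{q^2}{12\pi}\Omega^3\alpha^2+\cO\big(L^{-2}\sqrt{\beps}+L^{-1/2}\sqrt\cB+R\cB\big).\label{f2}
\end{align}
\end{lemma}

\begin{proof}
On $\cS$ the weight $b$ is comparable to $1/R$, with absolute constants. By Lemma \ref{ret}(b), $\psi$ is there approximated by
\[
\mon=-\frac{Q_1+Q_2}{4\pi r},\qquad\dip=-\frac q{4\pi}\,\omega\cdot\Big(\frac{\dot d(t-r)}r+\frac{d(t-r)}{r^2}\Big).
\]
Note that $|\dip|+R|\partial\dip|\lesssim L^{-1/2}/R$.

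\emph{Step 1: the motion of the center.} Since $|\psi_t|\lesssim L^{-1/2}R^{-2}$ on $\cS$, (\ref{elem}) and (\ref{s2}) give
\[
\int_\cS|\mo|\lesssim\sqrt\eps\,\big(R\cB+L^{-1}R^{-1}\big)^{1/2}.
\]
Taking the cross product of (\ref{Z}) with $P$ gives $|\dot Z\times P|\lesssim L^{-1}\int_\cS|\mo|+L^{-2}\eps$. So the last two error terms in (\ref{Jdot}) are $\cO({\cal N}/\Omega)$.

In the second integral of (\ref{Edot}) we have
\[
|\partial\phi|^2-|\partial w|^2=|\nabla\mon|^2+\cO(L^{-1/2}R^{-4}+R^{-2}|\partial w|).
\]
The first term drops out by parity, and the rest contributes $\cO({\cal N})$. The third integral is $\cO(\eps/R^2)$. Moreover $\Omega R/\delta$ is bounded independently of $\delta$. With $K=\partial_t+\Omega\partial_\theta$ we conclude from (\ref{L}) that
\begin{equation}\label{Kflux}
\dot\cL\le-\int\zeta'\big(K\psi\,\partial_r\psi+K\psi\,\partial_rw+Kw\,\partial_r\psi\big)+C_4\delta\,\cB+C{\cal N}.
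\end{equation}

\emph{Step 2: the terms containing $w$ or $\mon$.} Let $A$ be the matrix $\Omega(t)e_3\times$, and let $\nu(s)=\dot d(s)-Ad(s)$ for $t-3R\le s\le t$. By (\ref{rough}), $J(s)=J(t)+\cO(R\beps)$. Hence (\ref{o3}) and (\ref{o4}) hold at time $s$ with $J$, $\alpha$, $\Omega$ and $\beps$ evaluated at $t$. Together with (\ref{o1}) this gives
\[
|\nu|+R|\dot\nu|\lesssim\sqrt{\beps},\qquad d(s)=e^{(s-t)A}d(t)+\cO(R\sqrt{\beps}).
\]
With $Z$ frozen at its value at time $t$, we have $K\mon=0$ and, at $s=t-r$,
\begin{equation}\label{Kdip}
K\dip=-\frac q{4\pi}\omega\cdot\Big(\frac{\dot\nu}r+\frac\nu{r^2}\Big),\qquad\partial_r\dip=\frac q{4\pi}\omega\cdot\Big(\frac{\ddot d}r+\frac{2\dot d}{r^2}+\frac{2d}{r^3}\Big).
\end{equation}
Thus $|K\psi|\lesssim\sqrt{\beps}R^{-2}$ on $\cS$, and the second term in (\ref{Kflux}) is $\cO({\cal N})$.

For the third term, $\zeta'\partial_r\psi=\Psi+\cO(\sqrt{\beps}R^{-3})$, where
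\[
\Psi=\zeta'\Big\{\partial_r\mon+\frac q{4\pi}\omega\cdot\Big(\frac{A^2}r+\frac{2A}{r^2}+\frac2{r^3}\Big)e^{-rA}d(t)\Big\}.
\]
When we apply $K$ to $\Psi$, now with $Z$ and $\Omega$ depending on $t$, every term contains one of the factors $\nu(t)$, $\dot Z$, $\dot\Omega$. Since $|\dot\Omega|\lesssim L^{-2}\eps$, we get $|K\Psi|\lesssim\sqrt{\beps}R^{-4}$. Therefore
\[
\int\zeta'Kw\,\partial_r\psi=\int\Psi Kw+\cO({\cal N})=\frac d{dt}\int\Psi w+\cO({\cal N}).
\]

For the first term, $K\psi\,\partial_r\psi=K\psi\,\partial_r\mon+K\dip\,\partial_r\dip+\cO(\beps R^{-4})$, and
\[
\int\zeta'\partial_r\mon\,K\psi=\frac d{dt}\int\zeta'\partial_r\mon\,\psi+\int\psi\,\dot Z\cdot\nabla(\zeta'\partial_r\mon).
\]
In the last integral $\psi=\mon+\cO(L^{-1/2}/R)$, and $\mon$ drops out by parity. So this integral is $\cO(L^{-9/2})$. Both quantities that have appeared under $d/dt$ are $\cO(L^{-3/4}\sqrt\eps)$.

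\emph{Step 3: the dipole wave.} Integrating (\ref{Kdip}) over spheres gives
\[
-\int\zeta'K\dip\,\partial_r\dip\,dx=\frac{q^2}{12\pi}\int\zeta'(r)\big\{\dot\nu\cdot\ddot d+\partial_sU\big\}_{s=t-r}\,dr,
\]
where
\[
U=\frac{\frac32|\dot d|^2-\Omega j}r+\frac{2\,d\cdot\dot d}{r^2}+\frac{|d|^2}{r^3},\qquad j=e_3\cdot(d\times\dot d).
\]
By (\ref{o3}) and (\ref{o4}), $\Omega j=G/\alpha$ and $|d\times\dot d|^2=G\alpha$ up to factors $1+\cO(L\beps)$. We insert $\ddot d=-Gd/|d|^3+\cO(\beps/L)$ and find
\begin{align*}
\dot\nu\cdot\ddot d&=|\ddot d|^2-\Omega e_3\cdot(\dot d\times\ddot d)=\frac{G^2(\alpha-|d|)}{\alpha|d|^4}+\cO(L^{-3}\beps),\\
\partial_s^2|d|&=\frac{|d\times\dot d|^2}{|d|^3}+\frac{d\cdot\ddot d}{|d|}=\frac{G(\alpha-|d|)}{|d|^3}+\cO(\beps/L).
\end{align*}
Since $(\alpha-|d|)^2\lesssim L^3\beps$, it follows that
\[
\dot\nu\cdot\ddot d=\frac G{\alpha^2}\,\partial_s^2|d|+\cO(L^{-3}\beps).
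\]
The function $\tilde U=U+G\alpha^{-2}\partial_s|d|$ is $\cO(L^{-5/2})$, because $\partial_s|d|=\nu\cdot d/|d|$. It depends on $t$ also through $J(t)$, but $|\dot J\,\partial_J\tilde U|\lesssim L^{-3}\eps$. Hence (\ref{f1}) holds with
\[
{\cal R}=\frac{q^2}{12\pi}\int\zeta'(r)\,\tilde U|_{s=t-r}\,dr-\int\Psi w-\int\zeta'\partial_r\mon\,\psi .
\]

\emph{Step 4: the angular momentum.} The radial function $\mon$ does not contribute to $\int\zeta'\partial_\theta\phi\,\partial_r\phi$. By Step 1, Lemma \ref{ret}(b) and the Cauchy-Schwarz inequality, $\dot J$ equals
\[
\int\zeta'\partial_\theta\dip\,\partial_r\dip\,dx=\frac{q^2}{12\pi}\int\zeta'(r)\,e_3\cdot\Big(\dot d\times\ddot d+\frac{d\times\ddot d}r\Big)_{s=t-r}dr
\]
up to the error in (\ref{f2}). Here $e_3\cdot(\dot d\times\ddot d)=\Omega^3\alpha^2+\cO(L^{-2}\sqrt{\beps})$, $d\times\ddot d=\cO(\beps)$ and $\int\zeta'dr=-1$.
\end{proof}

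\subsection{Conclusion}\label{concl}

Put $\beta=c_0/(4C_3)$. Fix $\delta$ so small that the preceding lemmas hold and $C_4\delta\le\beta c_1/4$. For $t\le3R$, Lemma \ref{start}, (\ref{coer}), (\ref{rough}) and Gronwall's lemma give $\beps\lesssim L^{-3/2}$. For $t\ge3R$ consider ${\cal H}=\cL-\beta{\cal M}-{\cal R}$. By (\ref{coer}), Lemmas \ref{mor} and \ref{flux}, and Young's inequality,
\[
\frac{c_0}2\eps-CL^{-3/2}\le{\cal H}\le C\eps,\qquad\dot{\cal H}+\frac{\beta c_1}2\cB\le CL^{-3}\beps+\beta a .
\]
Therefore
\[
\beps(t)+\int_{3R}^t\cB\,ds\lesssim L^{-3/2}+L^{-3}\int_0^t\beps\,ds .
\]
Since $t_*\le T_0L^3$, Gronwall's lemma yields
\begin{equation}\label{final}
\beps(t)+\int_{3R}^t\cB\,ds\lesssim L^{-3/2}\qquad(t<t_*).
\end{equation}

We have $\frac d{dt}\alpha^3=6\alpha^3\dot J/J$. The main term of (\ref{f2}) contributes $-q^2G/(2\pi m)=-\Gamma$ to this derivative. By (\ref{final}), the time integral of the error in (\ref{f2}) is $\cO(L^{1/4})$. On $[0,3R]$, $J$ changes by $\cO(1)$. Hence
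\[
\alpha^3=L^3-\Gamma t+\cO(L^{11/4}),\qquad\alpha=\alpha_L+\cO(L^{3/4}).
\]
Together with (\ref{final}) and Lemmas \ref{coerc} and \ref{orbit}, this strictly improves every bound assumed in (\ref{A1}) and (\ref{A2}). The equations (\ref{eta}) and (\ref{Z}) remain regular, and $u$ is continuous in time with values in $\dot H^1$. So the estimates hold on all of $[0,T_0L^3]$.

Parts (a), (b) and (c) of the theorem now follow from Lemmas \ref{struct} and \ref{orbit}. The first bound in (d) is (\ref{s3}). For the second, conservation of the total energy and $|\cL|\lesssim L^{-3/2}$ give
\[
\frac12\int(1-\zeta)|\partial\phi|^2=\int\en-{\cal E}+\cO(L^{-3/2})={\rm const}+\frac g{2\alpha}+\cO(L^{-3/2}).
\]
At $t=0$ the left-hand side is $\cO(L^{-3/2})$. At any time, the part of it coming from the complement of $U_t$ is $\cO(L^{-3/2})$. This proves Theorem \ref{thm1}.\hfill$\Box$

\section{Proof of Theorem \ref{thm2}}\label{proof2}

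We first construct stars with one component and $\kappa_1=1$. Put $\Theta(U)=\Pi(-U,1)$, so that $\Pi(\phi,E)=E^4\Theta(\log E-\phi)$. Then $\Theta=0$ for $U\le0$ and $\Theta'>0$ for $U>0$, and $\Theta'(U)/U^{3/2}$ has a positive limit as $U\downarrow0$. In this section $r=|x|$. For $b>0$ let $U$ be the radial solution of
\[
-\Delta U=\Theta'(U),\qquad U(0)=b .
\]
It is strictly decreasing, and it has a zero. Otherwise $-r^2U'\ge cr^3U^{3/2}$, whence $U\lesssim r^{-4}$; but a positive superharmonic function is at least $c/r$ for large $r$. Beyond its zero $U$ is harmonic, so $U(\infty)\in(-\infty,0)$. With $E=e^{U(\infty)}$, the function
\[
\phi(x)=\log E-U(E^2|x|)
\]
is a star with $\phi(0)<-b$. As $b\to0$, the functions $b^{-1}U(b^{-1/4}r)$ converge to a Lane-Emden solution of index $3/2$. This solution has a zero by the same argument. Hence $\phi(0)=\cO(b)$. Since $\|\nabla\phi\|^2=-\int\sigma\phi\le|\phi(0)|Q$, (\ref{virial}) shows that the ratio of gravitational to inertial mass tends to $1$ as $b\to0$.

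Each of these stars is nondegenerate, however deep its potential. The identity (\ref{squares}) below plays the role of Chandrasekhar's variational formula for radial pulsations \cite{chandra}.

\begin{lemma}\label{nondeg}
Let $\lambda(z)=-\int\Pi_{\phi E}\,z\big/\int\Pi_{EE}$. Then
\[
{\cal D}(z):=\int\big(|\nabla z|^2-D^2\Pi(\phi,E)[z,\lambda(z)]\big)dx\ge c\|\nabla z\|^2
\]
for some $c>0$ and all $z\in\dot H^1$ with $\int z\nabla\sigma=0$.
\end{lemma}

\begin{proof}
The form ${\cal D}$ is a compact perturbation of $\|\nabla z\|^2$, and it splits over spherical harmonics. It suffices to show that ${\cal D}\ge0$, with kernel spanned by the $\partial_j\phi$.

On harmonics of degree $l\ge1$ we have $\lambda=0$. The function $\phi'>0$ solves $(-\Delta+2r^{-2}-\Pi_{\phi\phi})\phi'=0$. Hence
\[
{\cal D}(z)=\int\Big(\phi'^2\big(\partial_r(z/\phi')\big)^2+\frac{l(l+1)-2}{r^2}z^2\Big)dx,
\]
which settles this case.

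For radial $z\ne0$ we show ${\cal D}(z)>0$. Eigenfunctions of ${\cal D}$ with nonpositive eigenvalue are $C^1$, so we may assume $z\in C^1$. Let $\epsilon(\phi,n)$ be the integral of $H$ over the centered ball of volume $n$ in momentum space. Then $\Pi=\sup_n(En-\epsilon)$. Inside the star, $n=\Pi_E$, $\epsilon_n=E$ and $\epsilon_\phi=\sigma$. Put $n_1=\Pi_{\phi E}z+\Pi_{EE}\lambda$. Then $\int n_1=0$, and by Legendre duality
\[
-D^2\Pi[z,\lambda]=D^2\epsilon[z,n_1]-2\lambda n_1 .
\]
Write $n_1=-r^{-2}(r^2ny)'$ with $y(0)=0$, and put $\vartheta=y'+2y/r$ and $\hat z=z+y\phi'$. At the surface $r=r_0$ of the star, $n$ and $\sigma$ vanish to order $3/2$ and $\Pi$ to order $5/2$. Since $\int n_1=0$, the function $y$ is bounded and $y'=\cO((r_0-r)^{-1})$. So the integrals below converge and no boundary terms occur.

Let $\Lambda=\int_{H<E}e^{2\phi}|p|^2H^{-3}dp$. Differentiation and the divergence theorem in $p$ give
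\[
\epsilon_{\phi\phi}=\sigma+\Lambda,\qquad n\epsilon_{\phi n}=\sigma-\tfrac13\Lambda,\qquad n^2\epsilon_{nn}=\tfrac43\Pi+\tfrac19\Lambda .
\]
We have $(z,n_1)=(\hat z,-n\vartheta)-y(\phi',n')$, and the Hessian matrix of $\epsilon$ maps $(\phi',n')$ to $(\sigma',0)$. Therefore
\[
D^2\epsilon[z,n_1]=\sigma\hat z^2+\Lambda(\hat z+\tfrac13\vartheta)^2+\tfrac43\Pi\vartheta^2-2\hat z(\sigma\vartheta+y\sigma')+y^2\sigma'\phi' .
\]
Integrating by parts with $\Delta\phi=\sigma$ and $\Pi'=-\sigma\phi'$, we find
\begin{align*}
\int\big(-2\hat z(\sigma\vartheta+y\sigma')+y^2\sigma'\phi'\big)dx&=\int\big(2\sigma yz'+\sigma^2y^2-4\sigma\phi'y^2/r\big)dx,\\
\int\big(\tfrac43\Pi\vartheta^2-4\sigma\phi'y^2/r\big)dx&=\tfrac43\int\Pi\,(y'-y/r)^2dx .
\end{align*}
Altogether
\begin{equation}\label{squares}
{\cal D}(z)=\int\Big((z'+\sigma y)^2+\sigma\hat z^2+\Lambda(\hat z+\tfrac13\vartheta)^2+\tfrac43\Pi\,(y'-y/r)^2\Big)dx .
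\end{equation}
If this vanishes, then $\hat z=\vartheta=y'-y/r=0$ in the star. So $y=0$, $z'=0$ and $z=0$.
\end{proof}

To obtain a stable pair we make the second star small and dense. We then fill its potential well with the matter of the first star, up to the common Fermi level.

Fix any $b_*>0$, and let $\phi_*$ be the corresponding one-component star, with level $E_*$. Its ratio $s_*$ of gravitational to inertial mass is less than $1$. Choose a one-component star $\phi_1$, with level $E_1$, so shallow that
\[
\phi_1(0)>\log E_*,\qquad Q_1/M_1>s_* .
\]
Let $\kappa_1=1$ and $\kappa_2=\kappa\gg1$. For $E_2$ near $E_*$ the second component is absent from $\phi_1$, so $\phi_1$ is also a star for $k=2$. Consider the radial solution of
\[
\Delta\tilde\phi=-\Pi_\phi(\tilde\phi,E_2)-\kappa^{-1}\Pi_\phi(\tilde\phi,E_1),\qquad\tilde\phi(0)=\log E_2-b_* .
\]
For $(E_2,\kappa^{-1})$ near $(E_*,0)$ it is harmonic outside a fixed ball. So $\tilde\phi(\infty)$ depends continuously on these parameters, and for $\kappa^{-1}=0$ it equals $\log(E_2/E_*)$. By the intermediate value theorem there are $E_2=E_2(\kappa)\to E_*$ with $\tilde\phi(\infty)=0$. Then $\phi_2(x)=\tilde\phi(\kappa^{1/2}x)$ is a star with $\phi_2(0)<-b_*$. As $\kappa\to\infty$ we have $\tilde\phi\to\phi_*$ and $Q_2/M_2\to s_*$. Thus $\Gamma>0$ for large $\kappa$.

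It remains to check (\ref{stable}). Write $z_2(x)=\kappa^{1/4}\tilde z(\kappa^{1/2}x)$, so that $\|\nabla z_2\|=\|\nabla\tilde z\|$. Let ${\cal D}^1,\lambda^1$ and ${\cal D}^*,\lambda^*$ be the objects of Lemma \ref{nondeg} for $\phi_1$ and $\phi_*$. We choose $\lambda=(\lambda^1(z_1),\kappa^{1/4}\lambda^*(\tilde z))$.

The first star contributes ${\cal D}^1(z_1)$ to (\ref{stable}). The gradient term and the second component of the second star contribute ${\cal D}^*(\tilde z)+o(1)\|\nabla\tilde z\|^2$. The first component of the second star has bounded coefficients supported in a ball of radius $\cO(\kappa^{-1/2})$. By Sobolev's inequality it contributes $o(1)(\|\nabla z_1\|^2+\|\nabla z_2\|^2)$. Finally, the orthogonality conditions on $\tilde z$ converge in the dual of $\dot H^1$ to those for $\phi_*$. So (\ref{stable}) follows from Lemma \ref{nondeg} for large $\kappa$.\hfill$\Box$

\section{Appendix}\label{app}

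We use the notation of Section \ref{proof1}.

\subsection{The retarded field}

Part (a) of the following lemma uses only (\ref{A1}). Part (b) also uses Lemmas \ref{coerc} and \ref{orbit}, and is needed only in Lemma \ref{flux}.

\begin{lemma}\label{ret}
(a) Let $\tilde\rho=\min_a|x-\eta_a(t)|\ge\ell L/20$. Then
\[
|\psi|\lesssim\frac1{\tilde\rho},\quad|\psi-\phi_\eta|\lesssim\frac{L^{-1/2}}{\tilde\rho},\quad|\nabla\psi|\lesssim\frac1{\tilde\rho^2}+\frac{L^{-2}}{\tilde\rho},\quad|\psi_t|\lesssim\frac{L^{-1/2}}{\tilde\rho^2}+\frac{L^{-2}}{\tilde\rho}.
\]
The terms containing $L^{-2}$ are absent if $\tilde\rho\ge3t$.

(b) For $3R\le t<t_*$ and $x\in\cS$, with $Z$ frozen when differentiating in time,
\[
|\psi-\mon-\dip|+R\,|\partial(\psi-\mon-\dip)|\lesssim L^{1/2}\beps/R .
\]
\end{lemma}

\begin{proof}
The function $-4\pi\psi$ is the superposition, with weights $\sigma_a(x')\,dx'$, of the Li\'enard-Wiechert potentials of the world lines $y=\eta_a+x'$:
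\[
V(t,x)=\frac1{|x-y(s)|-(x-y(s))\cdot\dot y(s)},\qquad s+|x-y(s)|=t .
\]
With $n=(x-y)/|x-y|$ we have $\partial_ts=(1-n\cdot\dot y)^{-1}$ and $\nabla s=-n\,\partial_ts$. Hence
\[
\partial V=\frac{\Phi_0(n,\dot y)}{|x-y|^2}+\frac{\Phi_1(n,\dot y)\,\ddot y}{|x-y|}
\]
with smooth $\Phi_j$. The time component of $\Phi_0$ vanishes at $\dot y=0$. Also $|x-y(s)|=|x-y(t)|(1+\cO(L^{-1/2}))$, and $\ddot y=0$ for $s<0$. This gives (a).

In (b), the quantities $(y(s)-Z(t))/R$, $\dot y(s)$ and $R\ddot y(s)$ are $\cO(L^{-1/2})$. We expand $V$ and $R\,\partial V$ to first order in them, with a remainder $\cO(L^{-1}/R)$. The result is the function
\[
\frac1r+\omega\cdot\Big(\frac{\dot y(t-r)}r+\frac{y(t-r)-Z}{r^2}\Big)
\]
and $R$ times its derivatives, except that $y,\dot y,\ddot y$ are evaluated at $s$ in place of $t-r$. These two times are positive and differ by $\cO(L)$. Passing from one to the other changes $y/R$ and $\dot y$ by $\cO(L^{-1})$. By (\ref{o1}) it changes $R\ddot y$ by $\cO(L^{1/2}\beps)$. Finally,
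\[
\sum_aQ_a(\eta_a-Z(t))=q\,d+(Q_1+Q_2)(Y-Z(t)).
\]
By (\ref{o2}) and $|Y(t)-Z(t)|\lesssim L^{1/2}$, the second summand contributes only to the error.
\end{proof}

\subsection{Local averages of $w$}

The energy bound alone would give $\sqrt{\eps/\varrho}$ for the average of $w$ over a ball of radius $\varrho$. Huygens' principle gives more. The proof uses (\ref{A1}), (\ref{param}) and (\ref{s1}), but not Lemma \ref{orbit}.

\begin{lemma}\label{avg}
For $\varrho\ge L$ there is a function $a_\varrho(t)\ge0$ with $a_\varrho\lesssim L^{-1}$ and $\int_0^{t_*}a_\varrho^2\,dt\lesssim\varrho L^{-2}$ such that
\[
\Big|\int\Phi\,w(t)\,dx\Big|\lesssim\frac{\sqrt{\beps(t)}}\varrho+\frac{L^{1/2}}{\varrho^2}+\frac{a_\varrho(t)}{\sqrt\varrho}
\]
whenever $\Phi$ is supported in $\{|x-Z(t)|\le5\varrho\}$ and $|\Phi|+\varrho|\nabla\Phi|\le\varrho^{-3}$.
\end{lemma}

\begin{proof}
Let $w_0$ be the free wave with the initial data of $w$. Let $V$ be the free wave with data $(0,\Phi)$. Duhamel's formula gives
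\[
\int\Phi\,(w-w_0)(t)=-\int_0^t\!\int V(t-s,y)\Big(\mu(s,y)-\sum_a\sigma_a(y-\eta_a(s))\Big)dy\,ds .
\]
By Kirchhoff's formula, $V(t',\cdot)$ is supported in $\{||y-Z(t)|-t'|\le5\varrho\}$, and
\[
|V|+\varrho|\nabla V|\lesssim\varrho^{-1}(\varrho+t')^{-1}.
\]
By (\ref{s1}), the part of $\mu$ outside $B_1\cup B_2$ contributes $\cO(\varrho^{-1}\beps\log L)$, which is admissible by (\ref{range}). The rest of the source lies within distance $4L+L^{-1/2}(t-s)$ of $Z(t)$. It therefore contributes only for $t-s\lesssim\varrho$. For such $s$, (\ref{s1}) and $|\xi_a-\eta_a|\le2L^{1/2}$ bound the inner integral by $C(\sqrt{\beps}\varrho^{-2}+L^{1/2}\varrho^{-3})$. This accounts for the first two terms.

For $t\le0$ the field of the source $\sigma_a$, moving with $v=\dot\eta_a(0)$, is obtained from a translate of $\phi_a$ by the Fourier multiplier $|k|^2/(|k|^2-(v\cdot k)^2)=1+\cO(L^{-1})$. By (\ref{IC}), (\ref{init}) and Hardy's inequality, the function $g_0=|\partial w(0)|+|w(0)|/|y|$ thus satisfies $\|g_0\|\lesssim L^{-1}$. Let
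\[
\Sigma_t=\{y:||y-Z(t)|-t|\le5\varrho\},\qquad a_\varrho(t)=\|g_0\|_{L^2(\Sigma_t)}.
\]
On $\Sigma_t$ we have $|y|\lesssim\varrho+t$, and $|\Sigma_t|\lesssim\varrho(\varrho+t)^2$. Kirchhoff's formula gives
\[
\int|\Phi\,w_0(t)|\lesssim\frac1{\varrho(\varrho+t)}\int_{\Sigma_t}g_0\lesssim\frac{a_\varrho(t)}{\sqrt\varrho}.
\]
Since $|\dot Z|\le1/2$, each $y$ belongs to $\Sigma_t$ for a set of times of measure at most $20\varrho$. This bounds $\int a_\varrho^2\,dt$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bauer} {\sc Bauer S.:} Post-Newtonian approximation of the Vlasov-Nordstr\"om system, ArXiv preprint {\tt math-ph/0410048}

\bibitem{bauer18} {\sc Bauer S.:} A non-relativistic model of plasma physics containing a radiation reaction term, ArXiv preprint {\tt 1604.05869}

\bibitem{bkrr} {\sc Bauer S., Kunze M., Rein G.\,\& Rendall A.D.:} Multipole radiation in a collisionless gas coupled to electromagnetism or scalar gravitation, {\em Comm.~Math.~Phys.~}{\bf 266}, 267-288 (2006)

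\bibitem{cal03} {\sc Calogero S.:} Spherically symmetric steady states of galactic dynamics in scalar gravity, {\em Classical Quantum Gravity} {\bf 20}, 1729-1741 (2003)

\bibitem{cal06} {\sc Calogero S.:} Global classical solutions to the 3D Nordstr\"om-Vlasov system, {\em Comm.~Math.~Phys.~}{\bf 266}, 343-353 (2006)

\bibitem{calee} {\sc Calogero S.\,\& Lee H.:} The non-relativistic limit of the Nordstr\"om-Vlasov system, {\em Commun.~Math.~Sci.~}{\bf 2}, 19-34 (2004)

\bibitem{css} {\sc Calogero S., S\'anchez \'O.\,\& Soler J.:} Asymptotic behavior and orbital stability of galactic dynamics in relativistic scalar gravity, {\em Arch.~Rational Mech.~Anal.~}{\bf 194}, 743-773 (2009)

\bibitem{chandra} {\sc Chandrasekhar S.:} The dynamical instability of gaseous masses approaching the Schwarzschild limit in general relativity, {\em Astrophys.~J.~}{\bf 140}, 417-433 (1964)

\bibitem{def} {\sc Damour T.\,\& Esposito-Far\`ese G.:} Tensor-multi-scalar theories of gravitation, {\em Classical Quantum Gravity} {\bf 9}, 2093-2176 (1992)

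\bibitem{eardley} {\sc Eardley D.M.:} Observable effects of a scalar gravitational field in a binary pulsar, {\em Astrophys.~J.~}{\bf 196}, L59-L62 (1975)

\bibitem{eih} {\sc Einstein A., Infeld L.\,\& Hoffmann B.:} The gravitational equations and the problem of motion, {\em Ann.~of Math.~}{\bf 39}, 65-100 (1938)

\bibitem{gr} {\sc Guo Y.\,\& Rein G.:} Stable steady states in stellar dynamics, {\em Arch.~Rational Mech.~Anal.~}{\bf 147}, 225-243 (1999)

\bibitem{kr} {\sc Kunze M.\,\& Rendall A.D.:} Simplified models of electromagnetic and gravitational radiation damping, {\em Classical Quantum Gravity} {\bf 18}, 3573-3587 (2001)

\bibitem{ks} {\sc Kunze M.\,\& Spohn H.:} Post-Coulombian dynamics at order $c^{-3}$, {\em J.~Nonlinear Science} {\bf 11}, 321-396 (2001)

\bibitem{lmr} {\sc Lemou M., M\'ehats F.\,\& Rapha\"el P.:} Orbital stability of spherical galactic models, {\em Invent.~Math.~}{\bf 187}, 145-194 (2012)

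\bibitem{mccann} {\sc McCann R.J.:} Stable rotating binary stars and fluid in a tube, {\em Houston J.~Math.~}{\bf 32}, 603-631 (2006)

\bibitem{mw} {\sc Mirshekari S.\,\& Will C.M.:} Compact binary systems in scalar-tensor gravity: equations of motion to 2.5 post-Newtonian order, ArXiv preprint {\tt 1301.4680}

\bibitem{morawetz} {\sc Morawetz C.S.:} Time decay for the nonlinear Klein-Gordon equation, {\em Proc.~Roy.~Soc.~London A} {\bf 306}, 291-296 (1968)

\bibitem{nordtvedt} {\sc Nordtvedt K.:} Equivalence principle for massive bodies II. Theory, {\em Phys.~Rev.~}{\bf 169}, 1017-1025 (1968)

\bibitem{oliynyk} {\sc Oliynyk T.A.:} Post-Newtonian expansions for perfect fluids, {\em Comm.~Math.~Phys.~}{\bf 288}, 847-886 (2009)

\bibitem{perthame} {\sc Perthame B.:} Time decay, propagation of low moments and dispersive effects for kinetic equations, {\em Comm.~Partial Differential Equations} {\bf 21}, 659-686 (1996)

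\bibitem{peters} {\sc Peters P.C.:} Gravitational radiation and the motion of two point masses, {\em Phys.~Rev.~}{\bf 136}, B1224-B1232 (1964)

\bibitem{rendall} {\sc Rendall A.D.:} The Newtonian limit for asymptotically flat solutions of the Vlasov-Einstein system, {\em Comm.~Math.~Phys.~}{\bf 163}, 89-112 (1994)

\bibitem{stuart} {\sc Stuart D.M.A.:} Geodesics and the Einstein nonlinear wave system, {\em J.~Math.~Pures Appl.~}{\bf 83}, 541-587 (2004)

\bibitem{weinstein} {\sc Weinstein M.I.:} Modulational stability of ground states of nonlinear Schr\"odinger equations, {\em SIAM J.~Math.~Anal.~}{\bf 16}, 472-491 (1985)

\end{thebibliography}
\end{document}
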